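\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\age}{age}
\newcommand{\sect}[1]{\par\vspace{1cm}\noindent{\large\bf #1}\par\nopagebreak\vspace{0.5cm}}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1:}\ \itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1:}\ }{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
{\Large\bf Simple factors of Jacobians with group action}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

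\begin{abstract}
\noindent
The Jacobian of a Galois covering with group $G$ has one isogeny factor for each irreducible rational representation of $G$. We ask how many very general branch points force this factor to be simple, with the largest possible monodromy group. For a monomial complex representation of degree $d$ the answer is $2d+5$, and for a representation defined over $\Q$ it is $2d+1$. Both numbers are optimal for every $d$. For an arbitrary representation $6d+1$ points suffice. Over the projective line we also obtain, for monomial representations and for real characters, a criterion which does not involve $d$.
\end{abstract}

\sect{Introduction}

\noindent
Consider a Galois covering $\pi:X\to Y$ of smooth projective complex curves with group $G$. Lange and Recillas [LR] attached an abelian variety $B_W$ to every irreducible $\Q$-representation $W$ of $G$ in such a way that
\[
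JX\sim\prod_W A_W,\qquad A_W\sim B_W^{\,n_W}.
\]
Here $A_W$ is the isotypical component, and $n_W$ is the dimension of $W$ over the skew field $D_W=\End_G(W)$. They also proved that no $B_W$ vanishes if $g_Y\ge2$. This leaves open what happens over curves of smaller genus, and whether $B_W$ can be decomposed any further.

The dimension of $B_W$ was computed by Rojas [Ro]. Simplicity for a very general covering is usually deduced from the size of the monodromy group. For abelian $G$ this group has been studied by many authors, among them Deligne--Mostow [DM], Looijenga [Lo], Venkataramana [V] and Menet--Nguyen [MN]. A statement of Boggi and Looijenga for arbitrary $G$ was retracted (see [LL]). The closest earlier work is that of Landesman, Litt and Sawin [LLS]. They showed that the monodromy is as large as possible if $g_Y$ is large compared with the degree $d$ of the complex representation in question. They conjectured the same for every genus, once the number of branch points with nontrivial local monodromy exceeds some function $c(g_Y,d)$ ([LLS], Conjecture 1.13). As evidence they proved that no nonzero vector has finite orbit when this number exceeds $3d^2/\sqrt{g_Y+1}+8d$.

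Our purpose is to prove this conjecture with a bound which is optimal for large classes of representations. Let $z_1,\dots,z_n$ be the branch points of $\pi$, and let $\gamma_j$ generate the stabilizer of a point $x_j$ over $z_j$. Let $W$ be nontrivial and let $V$ be an irreducible constituent of $W\otimes\C$. Put
\[
d=\dim V,\qquad k_j=\dim(\gamma_j-1)V,\qquad b=\#\{j: k_j>0\},\qquad \kappa=\max_j k_j .
\]
The multiplicity of $V$ in $H^1(X,\C)$ is
\[
h=(2g_Y-2)d+\sum_j k_j. \tag{1}
\]
Finally put $e=1$ if the character of $V$ is real. Otherwise let $e$ be the least degree of a representation of a subgroup from which $V$ is induced. Thus $e\le d$, and $e=1$ for monomial $V$. None of these numbers changes under Galois conjugation of $V$.

\begin{stm}{Theorem}
Let $Y$ be an arbitrary curve and let the branch points be very general. Suppose that one of the following holds:
\begin{itemize}
\item[\rm(a)] $b>2d+4e$;
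\item[\rm(b)] $V$ is defined over $\Q$ and $b>2d$;
\item[\rm(c)] $Y=\PP^1$ and $h>2\kappa(\kappa-1)+4\kappa e$.
\end{itemize}
Then $B_W$ is nonzero and simple, and $\End_\Q(B_W)\simeq D_W$. Moreover, as the branch points move on $Y$, the connected algebraic monodromy group on $H^1(A_W,\Q)$ is the derived group of the connected centralizer of $G$ in the symplectic group.
\end{stm}

In particular the conjecture holds with $c(g_Y,d)=6d$. It holds with $2d+4$ whenever $V$ is monomial or has real character. This covers all representations of nilpotent, supersolvable and metabelian groups and of finite Coxeter groups. For every $d$ there is a monomial example with $b=2d+4$ in which $B_W$ is not simple, and a rational example with $b=2d$ in which $B_W=0$. When $e=1$, condition (c) reads $h>2\kappa(\kappa+1)$, a bound which depends neither on $d$ nor on $G$. We have not been able to decide whether $e$ can be replaced by $1$ for all $V$.

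Section 1 collects the Hodge theory we need. In Section 2 we expand holomorphic forms at a moving branch point, and show that a subvariation which misses some leading coefficient there must be small. Section 3 proves, by means of a Wronskian, that all leading coefficients do occur for a suitable conjugate of $V$. This is where the number $2d+4e$ arises. The theorem is proved in Section 4, together with a criterion for different factors to be non-isogenous. Section 5 contains the examples.

Two ideas are taken from [LLS]: to study subvariations by means of Schiffer variations, and to exclude nonstandard minuscule representations by the rank of the derivative of the period map. Pseudodifferential operators are used here in the manner familiar from the theory of the KP equation (see [SW]).

\sect{1. The variations of Hodge structure}

\noindent
Each of (a), (b), (c) implies $n\ge4$, which we assume throughout. The Teichm\"uller space $\cT$ of $(Y;z_1,\dots,z_n)$ carries a family of $G$-coverings deforming $\pi$. Until the proof of the theorem, $Y$ varies as well as the branch points.

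For a complex representation $R$ of $G$, let $H_R\subset H^1(X,R)$ be the space of equivariant classes, and let $F_R=H_R^{1,0}$ be the space of equivariant holomorphic $R$-valued $1$-forms. The space $H_R$ is constant on $\cT$ and $F_R$ is a holomorphic subbundle. The cup product puts $H_R$ and $H_{R^*}$ in duality, and $F_{R^*}$ is the annihilator of $F_R$. We have $H^1(X,\C)=\bigoplus H_V\otimes V^*$, the sum being taken over the irreducible representations.

Choose $\gamma_j$ to act on the tangent line at $x_j$ as the smallest positive rotation. The {\it exponents} of an element in a representation are the numbers $\alpha\in[0,1)$ for which $\exp(2\pi i\alpha)$ is an eigenvalue, counted with multiplicity. Let $\age_j(V)$ be the sum of the exponents of $\gamma_j$ in $V$. The formula of Chevalley and Weil [CW] reads
\[
\dim F_{V^*}=(g_Y-1)d+\sum_j\age_j(V). \tag{1.1}
\]

The family descends to an algebraic family over the quotient of $\cT$ by a torsion free subgroup of finite index in the mapping class group. Let $\m$ be the complex Lie algebra of the Zariski closure of its monodromy on $H^1(X,\Q)$. Let $\theta_j\in\Hom(H^{1,0},H^{0,1})$ be the derivative of the period map in the direction which moves only $z_j$.

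\begin{stm}{Lemma 1.1}
The algebra $\m$ is semisimple. At every point of $\cT$ it is normalized by the Hodge grading and contains the $\theta_j$.
\end{stm}
\begin{pf}
Semisimplicity is [D1], 4.2.9. Hence $\m$ is the annihilator of its invariant tensors. By the theorem of the fixed part ([D1], 4.1) these form constant Hodge substructures. So they are preserved by the grading and killed by the $\theta_j$.
\end{pf}

Since $\m$ is defined over $\Q$, an automorphism $\sigma$ of $\C$ transports the representation $H_V$ of $\m$ to $H_{V^\sigma}$. We may therefore replace $V$ by any Galois conjugate. The choice will be made by the next lemma.

\begin{stm}{Lemma 1.2}
Let finitely many roots of unity $\lambda_\nu\ne1$ be given, with positive weights. There is a $\sigma$ such that the weighted mean of the exponents of the $\lambda_\nu^\sigma$ lies in $[\frac16,\frac56]$.
\end{stm}
\begin{pf}
The norm of $1-\lambda_\nu$ is a nonzero integer. So for some $\sigma$ the weighted mean of the numbers $\log|1-\lambda_\nu^\sigma|$ is nonnegative. The function $\log(2\sin\pi\alpha)$ is concave on $(0,1)$. Hence the mean exponent $\bar\alpha$ satisfies $2\sin\pi\bar\alpha\ge1$.
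\end{pf}

\sect{2. Expansions at a moving branch point}

\noindent
In this section $R$ is any complex representation, $k_j=\dim(\gamma_j-1)R$, and $k_1>0$. Let $w$ be a coordinate on $Y$ near $z_1$ and put $\zeta=w(z_1)$. Near $x_1$ the $\gamma_1$-invariant component of a form $s\in F_R$ is a holomorphic form in $w$. The component in $(\gamma_1-1)R$ is
\[
s^\sharp=\sum_\beta c_\beta\,\epsilon_\beta,\qquad \epsilon_\beta=(w-\zeta)^{\beta-1}dw,\qquad \gamma_1c_\beta=\exp(2\pi i\beta)c_\beta, \tag{2.1}
\]
where $\beta>0$ and $\beta\notin\Z$. We say that $s$ has {\it order at least $m$} at $z_1$ if only terms with $\beta>m$ occur. The same definition applies at every $z_j$.

Let $P\subset H_R$ be a linear subspace. Let $D=\sum m_jz_j+y_1+\dots+y_N$, where $m_j\ge0$ and the $y_\nu$ are further points of $Y$. Denote by $P(D)$ the space of forms in $P\cap F_R$ which have order at least $m_j$ at $z_j$ and vanish over the $y_\nu$. All dimensions are taken for general $(Y;z_j,y_\nu)$. Put
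\[
l_j(P,D)=\dim P(D)-\dim P(D+z_j),\qquad \rho(P)=\dim P(0)-\dim P(y),
\]
and $l_j(P)=l_j(P,0)$. Thus $l_j(P,D)\le k_j$ is the dimension of the space of leading coefficients at $z_j$, and $\rho(P)$ is the rank of evaluation at a general point.

\medskip
Let $S'$ be a small ball in the Teichm\"uller space of $(Y;z_2,\dots,z_n,y_1,\dots,y_N)$, with universal curve $\cY'$, and extend $w$ to a relative coordinate. Our parameter space is $S=S'\times\Delta$, where $\Delta$ is a disc with coordinate $\zeta$. We shrink $S$ whenever convenient. Let $\kk'\subset\kk$ be the fields of meromorphic functions on $S'$ and $S$. Passing to meromorphic sections, we regard $P(D)$ as a $\kk$-vector space.

The vector field $\partial=\partial/\partial\zeta$ on $\cY'\times\Delta$ moves $z_1$. Now let $y$ be either one of $z_2,\dots,z_n$, or a section of $\cY'$ away from the marked points. Since the Kodaira--Spencer map is onto, there is a vector field $\nabla_y$ on $\cY'$ with the following properties. It lies over a vector field $\delta_y$ on $S'$. Away from $y$ it is holomorphic and tangent to the marked sections. If $y=z_j$, it is holomorphic and transversal along $y$. Otherwise it has a simple vertical pole along $y$; this is the Schiffer variation. In the coordinate $w$ we have
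\[
\nabla_y=\delta_y+\xi_y(w)\,\partial/\partial w
\]
with $\xi_y$ independent of $\zeta$. So $\nabla_y$ commutes with $\partial$, and $\nabla_y+\xi_y(\zeta)\partial$ is tangent also to the section $z_1$.

These fields lift meromorphically to the family of coverings and act on relative forms by Lie derivation. This differentiates the periods, so it preserves the property of having class in $P$. Each of $\partial$ and $\nabla_y+\xi_y(\zeta)\partial$ lowers the order at only one point, and there by at most one. (For a Schiffer variation with pole $v^{-1}\partial/\partial v$, the derivative of $f(v)dv$ is $d(f/v)$ plus a holomorphic form.) Hence
\[
\partial P(D+z_1)\subset P(D),\qquad (\nabla_y+\xi_y(\zeta)\partial)\,P(D+y)\subset P(D). \tag{2.2}
\]

Let $\cR$ be the space of all formal series (2.1) with $c_\beta\in R\otimes\kk$, where now $\beta\notin\Z$ is only required to be bounded below. Let $\cR_m$ be the subspace on which $\beta>m$. Since no $\beta$ is an integer, $\partial:\cR_{m+1}\to\cR_m$ is bijective. So $\cR$ is a left vector space over the skew field
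\[
\E=\kk((\partial^{-1}))
\]
of formal pseudodifferential operators. By successive approximation, the dimension of an $\E$-subspace $\Lambda$ equals the $\kk$-dimension of its space of leading terms $(\Lambda\cap\cR_m)/(\Lambda\cap\cR_{m+1})$, for any $m$. In particular $\dim_\E\cR=k_1$. Let $\Lambda(P,D)\subset\cR$ be the $\E$-span of $P(D)^\sharp$.

\begin{stm}{Lemma 2.1}
We have $\dim_\E\Lambda(P,D)=l_1(P,D)$. In particular $l_1(P,D)$ does not increase with $D$. If $l_1(P,D+y)=l_1(P,D)$, then $\nabla_y$ preserves $\Lambda(P,D)$.
\end{stm}
\begin{pf}
Let $s_1,\dots,s_l$ give a basis of $P(D)/P(D+z_1)$. The $s_\nu^\sharp$ have independent leading terms, so they are independent over $\E$. By (2.2),
\[
P(D)^\sharp\subset\sum\kk s_\nu^\sharp+\partial^{-1}P(D)^\sharp .
\]
Iterating this inclusion shows that they span $\Lambda(P,D)$. Under the last hypothesis they can be chosen in $P(D+y)$, and then $\nabla_ys_\nu^\sharp\in\Lambda(P,D)$ by (2.2). This suffices, since $[\nabla_y,E]=\delta_y(E)\in\E$ for $E\in\E$.
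\end{pf}

\begin{stm}{Lemma 2.2}
Let $\Lambda\ne\cR$ be an $\E$-subspace. Suppose that it is preserved by two vector fields $\xi(w)\partial/\partial w$ which do not depend on $\zeta$ and are linearly independent over $\kk'$. Then $\Lambda$ is killed by a nonzero linear form on $(\gamma_1-1)R$ with coefficients in $\kk'$.
\end{stm}
\begin{pf}
A basis of eigenvectors of $\gamma_1$ splits $\cR$ into $k_1$ lines over $\E$. The Lie derivative $L_\xi$ along either field is $\E$-linear and preserves each line. The subspace $\Lambda$ is the graph of an $\E$-linear map from the sum of some of these lines to the sum of the others. Every component $T$ of this map commutes with $L_\xi$, hence with $L_\xi+\xi(\zeta)\partial$. It suffices to show that $T$ is multiplication by an element of $\kk'$.

For $c\in\kk$ one computes
\[
(L_\xi+\xi(\zeta)\partial)(c\,\epsilon_\beta)=\bigl(\xi(\zeta)\,\partial c+\beta\,\xi'(\zeta)\,c\bigr)\epsilon_\beta+\text{higher terms}.
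\]
Suppose $T\ne0$, and write $T\epsilon_\alpha=\tau\epsilon_\beta+\text{higher terms}$, with $\tau\ne0$. Being $\E$-linear, $T$ shifts all orders by $\beta-\alpha$. Comparing leading terms gives
\[
\partial\tau/\tau=(\alpha-\beta)\,\xi'(\zeta)/\xi(\zeta).
\]
The two fields have different logarithmic derivatives. Hence $\alpha=\beta$ and $\tau\in\kk'$. Now $T-\tau$ is again $\E$-linear and commutes with both fields, but it raises orders. By what we just proved it is zero.
\end{pf}

Call $P$ {\it nondegenerate} if the values of every nonzero form in $P\cap F_R$ span $R$. The values always span a subrepresentation, so this is automatic for irreducible $R$.

\begin{stm}{Proposition 2.3}
Let $P$ be nondegenerate, let $P(D)\ne0$, and put $l=l_1(P,D)$. Then $l>0$. If $l<k_1$, the following hold.
\begin{itemize}
\item[\rm(i)] $\dim P(D)\le l\,\rho(P)$.
\item[\rm(ii)] Suppose that $g_Y=0$ and $N=0$. Then there are at least two indices $j\ge2$ such that $\nabla_{z_j}$ does not preserve $\Lambda(P,D)$. For these, $l_1(P,D+z_j)<l$. In particular $\dim P(D)\le l\cdot\max_j l_j(P)$.
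\end{itemize}
\end{stm}
\begin{pf}
If $l=0$, then $s^\sharp=0$ for all $s\in P(D)$. As $X$ is connected, all values of $s$ then lie in $R^{\gamma_1}\ne R$, which is excluded. For the same reason $\Lambda=\Lambda(P,D)$ cannot satisfy the conclusion of Lemma 2.2.

Let $l<k_1$. We claim that at most $\dim S'+1$ of the fields $\nabla_y$, for disjoint sections $y$, preserve $\Lambda$. Indeed, these fields are linearly independent over $\kk'$, as one sees from their behaviour along the sections $y$. Given $\dim S'+2$ of them, there are two independent $\kk'$-linear combinations with zero projection to $S'$. These are meromorphic vector fields along the fibres of $\cY'$, so their germs near $z_1$ are still independent. If they preserved $\Lambda$, Lemma 2.2 would apply. This proves the claim.

If $l_1(P,D+y)=l$ for general $y$, then after shrinking $S$ this holds for infinitely many disjoint sections $y$. This contradicts the claim and Lemma 2.1. So each additional general point lowers $l_1$, until the space of forms becomes zero. This takes at most $l$ points, and each of them imposes at most $\rho(P)$ conditions. This proves (i).

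In case (ii) we have $\dim S'=n-4$. So at most $n-3$ of the $n-1$ fields $\nabla_{z_j}$ preserve $\Lambda$. The remaining assertions follow from Lemma 2.1 and induction on $l$, since $l_j(P,D)\le l_j(P)$.
\end{pf}

Let $\cR^*$ be the space of series belonging to $R^*$. Define
\[
(\sigma,\tau)=\operatorname{Res}_{w=\zeta}\bigl\langle{\textstyle\int}\sigma,\tau\bigr\rangle\in\kk\qquad(\sigma\in\cR,\ \tau\in\cR^*),
\]
where the integral is taken term by term. This pairing satisfies the Leibniz rule for $\partial$ and for the $\nabla_y$. It vanishes on $\cR_m\times\cR^*_{-m}$ and is perfect on $(\cR_{-1}/\cR_0)\times(\cR^*_0/\cR^*_1)$. Let $s$ and $t$ be sections of $F_R$ and $F_{R^*}$, and let $m\ge0$. By the bilinear relations for differentials of the second kind, the cup product of $\partial^ms$ and $t$ is a fixed nonzero multiple of $(\partial^ms^\sharp,t^\sharp)$. For $m=1$ this gives:
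\[
\text{if } l_1(H_R)=l_1(H_{R^*})=k_1,\text{ then $\theta_1$ has generic rank $k_1$ on $H_R$.} \tag{2.3}
\]

\begin{stm}{Lemma 2.4}
Let $Q\subset H_{R^*}$ be the annihilator of $P$. Then
\[
\rho(P)+\rho(Q)\le\dim R,\qquad l_j(P)+l_j(Q)\le k_j\quad\text{for all } j .
\]
If $l_1(P)+l_1(Q)=k_1$, then $\Lambda(P,0)$ and $\Lambda(Q,0)$ are preserved by the same fields $\nabla_y$.
\end{stm}
\begin{pf}
Let $s\in P(0)$ and $t\in Q(0)$. The derivative of $s$ along the Schiffer variation at $y$ has class in $P$. Its cup product with $t$ is a nonzero multiple of the value at $y$ of the quadratic differential $\langle s,t\rangle$. So $\langle s,t\rangle=0$, which gives the first inequality.

Similarly $(\partial^ms^\sharp,t^\sharp)=0$ for $m\ge0$, and for $m<0$ this holds trivially. So $t^\sharp$ lies in the orthogonal space $\Lambda^\perp$ of $\Lambda=\Lambda(P,0)$. This space is closed and stable under $\kk$ and $\partial$. It is also stable under $\partial^{-1}$: for $\sigma\in\Lambda$ and $\tau\in\Lambda^\perp$ the Leibniz rule gives $(\sigma,\partial^{-1}\tau)=\partial^m(\partial^{-m}\sigma,\partial^{-1}\tau)$, which vanishes for large $m$. Thus $\Lambda^\perp$ is an $\E$-subspace containing $\Lambda(Q,0)$. Comparison of leading terms gives $\dim_\E\Lambda^\perp\le k_1-l_1(P)$. This proves the second inequality for $j=1$, and so for all $j$. In case of equality, $\Lambda(P,0)$ and $\Lambda(Q,0)$ are the orthogonal spaces of each other, and the last assertion follows from the Leibniz rule.
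\end{pf}

\sect{3. A Wronskian inequality}

\noindent
We return to the irreducible representation $V$. Suppose that it is induced from a representation $U$ of a subgroup $M\subset G$; the case $M=G$ is allowed. Put $u=\dim U$.

Let $x$ be a point over $z_j$. Let $\gamma$ be the distinguished generator of its stabilizer in $G$, and let $c$ be the ramification index of $X/M\to Y$ at the image of $x$. Then $\gamma^c$ generates the stabilizer of $x$ in $M$. Let $\age_x$ be the sum of the exponents of $\gamma^c$ in $U$, and put $k_x=cu-\dim U^{\gamma^c}$. Letting $x$ run through representatives of the $M$-orbits over $z_j$, we have $\sum k_x=k_j$. Put $\age_j(U)=\sum\age_x$, and let $k_j(U)$ be the total number of nonzero exponents in this sum.

An exponent $\alpha$ of $\gamma^c$ in $U$ gives rise to the exponents $(\alpha+\nu)/c$, $0\le\nu<c$, of $\gamma_j$ in $V$. Therefore
\[
k_j-2\age_j(V)=k_j(U)-2\age_j(U). \tag{3.1}
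\]

\begin{stm}{Proposition 3.1}
Suppose that $l_1(H_{V^*})<k_1$. Let $\kappa_j\ge k_j$ be numbers with $\kappa_1\le\kappa_j$ for all $j$. Then
\[
\sum_j\frac{\age_j(U)}{\kappa_j}\le\dim U .
\]
\end{stm}
\begin{pf}
We may assume $\kappa_1\le\dots\le\kappa_n$. Fix $Y$ and let the branch points vary in a small polydisc. We obtain commuting derivations $\partial_1,\dots,\partial_n$ of the field $\mathbf K$ of meromorphic functions on the total space of the family of coverings.

The leading coefficients of $F_{V^*}$ at $z_1$ form a proper subspace at the general point of $\cT$, hence at every point. So there is a nonzero equivariant principal part $\sum_{0<\beta<1}b_\beta(w-\zeta)^{-\beta}$ over $z_1$, with $b_\beta\in V$, whose residue pairing with $F_{V^*}$ vanishes. By Serre duality and averaging over $G$, it is the principal part of an equivariant meromorphic function $X\to V$ without other poles. After moving and shrinking the polydisc, this function can be chosen to depend holomorphically on the branch points. Its component $\psi$ in $U$ is a nonzero $M$-equivariant element of $U\otimes\mathbf K$.

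Order $\N^n$ lexicographically, comparing the last coordinates first, so that each $\N^t$ is an initial segment. Let $I$ be the set of $\mu\in\N^n$ such that $\partial^\mu\psi$ is not a $\mathbf K$-linear combination of earlier derivatives. Then $|I|\le u$. By differentiating a linear relation we see that $I$ is stable under decreasing a coordinate. Let $m_j$ be the largest value of $\mu_j$ on $I$. Counting the points of $I$ on the coordinate axes gives
\[
1+m_1+\dots+m_n\le u .
\]
We shall prove that for every $t=1,\dots,n$
\[
\sum_{j\le t}\age_j(U)\le\sum_{j\le t}(m_j+\delta_{1j})\,k_j , \tag{3.2}
\]
where $\delta_{1j}$ is the Kronecker symbol. The proposition follows from this by partial summation with the nonincreasing weights $1/\kappa_j$.

Put $I_t=I\cap\N^t$ and $a=|I_t|$. The $\partial^\mu\psi$ with $\mu\in I_t$ form a basis of a subspace $A\subset U\otimes\mathbf K$ which is stable under $\partial_1,\dots,\partial_t$. Regard $A$ as an $M$-equivariant meromorphic map to the Grassmannian of $a$-planes in $U$. This map is killed by $\partial_j$ for $j\le t$.

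Near a ramification point over $z_j$, coordinates on the total space are given by a root $p$ of $w-\zeta_j$, the coordinate $w$, and the other branch points. In these coordinates $\partial_j$ is a nonzero multiple of $\partial/\partial p$, and the stabilizer of the point acts only on $p$. Hence $A(\gamma x)=A(x)$ for all $\gamma$ in the normal subgroup $G_t$ generated by $\gamma_1,\dots,\gamma_t$. It follows that $A(x)$ is a module under the normal subgroup $G_t\cap M$ of $M$. Its character is independent of $x$ by continuity, and is therefore invariant under $M$. Since $U$ is irreducible, Clifford's theorem shows that this character is $a/u$ times the character of $U$.

On a general fibre $X$ consider the nonzero meromorphic function
\[
\Omega=\bigwedge_{\mu\in I_t}\partial^\mu\psi:\ X\to{\textstyle\bigwedge^a}U .
\]
It is holomorphic except over $z_1,\dots,z_t$. Let $x$ lie over $z_j$ with $j\le t$, and let $\gamma$ and $c$ be as above. We measure orders at $x$ in the coordinate $v=(w-\zeta_j)^{1/c}$ of $X/M$, and claim that
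\[
\operatorname{ord}_x\Omega\ \ge\ \frac au\,\bigl(\age_x-(m_j+\delta_{1j})k_x\bigr). \tag{3.3}
\]

Near $x$ the bundle $A$ has a frame which is holomorphic in $w$ and consists of eigenvectors of $\gamma^c$. Their exponents are those of $U$, with multiplicities multiplied by $a/u$. Write $\Omega$ as a determinant in this frame. The coefficient of $\partial^\mu\psi$ along a vector of exponent $\alpha$ is a series in $v$ with exponents in $\alpha+\Z$. If $j\ne1$, its order is at least $-c\mu_j$, and hence at least $\alpha-c\mu_j$. If $j=1$, its order exceeds $-c\mu_1-c$. In that case we must subtract from $\alpha-c\mu_1$ a further $c$ when $\alpha>0$, and a further $c-1$ when $\alpha=0$.

In each term of the determinant the numbers $\alpha$ add up to $\frac au\age_x$, and the further losses for $j=1$ add up to $\frac au k_x$. It remains to bound the losses $c\mu_j$ by $\frac au m_jk_x$.

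Suppose $c\ge2$. The set $I_t$ is a disjoint union of segments in the $j$-th direction starting at $\mu_j=0$, so the mean of $\mu_j$ on $I_t$ is at most $m_j/2$. The total loss is thus at most $cam_j/2\le(c-1)am_j\le\frac au m_jk_x$.

Suppose $c=1$. The $\gamma$-invariant component of $\psi$ is a holomorphic function of $w$ and the branch points, and so are its derivatives. So nothing is lost along vectors with $\alpha=0$. Along each of the $\frac au k_x$ other vectors the loss is at most $m_j$. This proves (3.3).

The sum of the orders of $\Omega$ over all points of $X/M$ is at most zero, as one sees by composing $\Omega$ with a general linear form and using that a principal divisor on $X$ has degree zero. Together with (3.3) this gives (3.2).
\end{pf}

\begin{stm}{Corollary 3.2}
Assume {\rm(a)}, {\rm(b)} or {\rm(c)}, and let $k$ be the least positive value of the $k_j$. After replacing $V$ by a Galois conjugate, we have
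\[
l_j(H_V)=l_j(H_{V^*})=k_j
\]
whenever $k_j=k$, and in case {\rm(c)} for all $j$.
\end{stm}
\begin{pf}
Put $\kappa_j=\max(k_j,k)$ in cases (a) and (b), and $\kappa_j=\kappa$ in case (c). If the character of $V$ is not real, choose $U$ of degree $e$. Apply Lemma 1.2 to the nonzero exponents occurring in the $\age_j(U)$, with weights $1/\kappa_j$. After conjugation we get
\[
\sum_j k_j(U)/\kappa_j\le 6\sum_j\age_j(U)/\kappa_j ,
\]
and the same inequality for $U^*$.

By symmetry and renumbering it suffices to exclude $l_1(H_{V^*})<k_1$, where $\kappa_1$ is minimal. If this inequality holds, then (3.1) and Proposition 3.1 give
\[
\sum_j\frac{k_j-2\age_j(V)}{\kappa_j}\le4e. \tag{3.4}
\]
If the character of $V$ is real, the left hand side is zero.

In cases (a) and (b) apply Proposition 3.1 once more, with $U=V$. It shows that the left hand side of (3.4) is at least $b-2d$, a contradiction. In case (c), formulas (1), (1.1) and (3.4) give $h-2\dim F_{V^*}\le4\kappa e$. On the other hand $\dim F_{V^*}\le(\kappa-1)\kappa$ by Proposition 2.3(ii). This contradicts (c).
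\end{pf}

\sect{4. Monodromy and endomorphisms}

\noindent
Assume (a), (b) or (c). Choose $V$ as in Corollary 3.2 and number the branch points so that $k_1=k$. By (2.3) the operator $\theta_1$ has generic rank $k$ on $H_V$. In particular both Hodge summands of $H_V$ are nonzero. A {\it subvariation} of $H_V$ is a linear subspace which is compatible with the Hodge decomposition at every point of $\cT$.

\begin{stm}{Lemma 4.1}
The only subvariations of $H_V$ are $0$ and $H_V$.
\end{stm}
\begin{pf}
Otherwise the polarization gives $H_V=P\oplus P'$ with two nonzero subvariations. Let $Q$ be the annihilator of $P$, so that $P(0)=P^{1,0}$ and $\dim Q(0)=\dim P'^{\,0,1}$.

If $P'^{\,1,0}=0$, then $P(0)=F_V$ and $l_1(P)=k$. Lemma 2.4 and Proposition 2.3 then give $Q(0)=0$, that is $P'=0$. If $P^{0,1}=0$, then $Q(0)=F_{V^*}$, and in the same way $P=0$. By symmetry all four Hodge summands of $P$ and $P'$ are nonzero.

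Exchanging $P$ and $P'$ if necessary, we have $\dim P(0)+\dim Q(0)\ge h/2$. The numbers $l_1(P)$ and $l_1(Q)$ are positive and their sum is at most $k$. So Proposition 2.3(i) and Lemma 2.4 give
\[
h/2\le l_1(P)\rho(P)+l_1(Q)\rho(Q)\le(k-1)d .
\]
In cases (a) and (b) this contradicts $h\ge bk-2d>2(k-1)d$. In case (c), Proposition 2.3(ii) gives $h/2\le k\kappa$, again a contradiction.
\end{pf}

\begin{stm}{Proposition 4.2}
The image $\m_V$ of $\m$ in $\End(H_V)$ is simple, and it is one of $\mathfrak{sl}(H_V)$, $\mathfrak{sp}(H_V)$, $\mathfrak{so}(H_V)$.
\end{stm}
\begin{pf}
Let $\eta$ be the Hodge grading operator at a point of $\cT$. Since $\theta_1\ne0$ in general, there is a simple ideal $\mathfrak s$ of $\m_V$ on which $\eta$ acts nontrivially. By continuity of the eigenvalues it does so at every point. Write $\eta=\eta_{\mathfrak s}+\eta'$, where $\eta_{\mathfrak s}\in\mathfrak s$ and $\eta'$ commutes with $\mathfrak s$. On a nontrivial irreducible $\mathfrak s$-module, $\eta_{\mathfrak s}$ has at least two eigenvalues, while $\eta$ has only two on $H_V$. So $\eta'$ is scalar on each nontrivial isotypical component of $\mathfrak s$. Every nontrivial irreducible $\mathfrak s$-submodule is therefore a subvariation. By Lemma 4.1 the algebra $\mathfrak s$ acts irreducibly, and hence $\m_V=\mathfrak s$.

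We use the following classification ([D2], 1.3; [S], \S3). If a semisimple element of a simple Lie algebra has exactly two eigenvalues in an irreducible representation, then this is a standard representation of a classical algebra, an exterior power of the standard representation of $\mathfrak{sl}_{m+1}$, or a spin or half-spin representation.

The orbit closure of the nilpotent element $\theta_1\in\m_V$ contains a long root vector ([CM], 4.3.3), whose rank is therefore at most $k$. In a spin or half-spin representation this rank is $h/4$. In $\bigwedge^\nu\C^{m+1}$ with $2\le\nu\le m-1$ it is $\binom{m-1}{\nu-1}\ge m-1$, and so
\[
h=\binom{m-1}{\nu-1}\frac{m(m+1)}{\nu(m+1-\nu)}\le k\,\frac{m(m+1)}{2(m-1)}\le\frac{(k+1)(k+2)}2 .
\]
Thus, if the proposition fails, then $k\ge2$ and $h\le\max\{4k,\frac12(k+1)(k+2)\}$. Since $k\le d$ and $k\le\kappa$, each of our hypotheses implies $h\ge2k^2-k$. This forces $k=2$ and $h\le8$, so $H_V$ is the spin representation of $\mathfrak{so}_7$, which is orthogonal. But for $k=2$ we have $h>8$ in cases (a) and (c), and in case (b) the representation $H_V$ is symplectic.
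\end{pf}

Let $V'\not\simeq V$ be irreducible, and suppose that $T:H_V\to H_{V'}$ is an isomorphism of $\m$-modules. The line $\Hom_\m(H_V,H_{V'})$ is stable under the Hodge grading, so $T$ is homogeneous. Its degree is zero, since otherwise it would kill one of the Hodge summands. Put $R=V\oplus V'$, let $P\subset H_R$ be the graph of $T$, and let $Q$ be its annihilator. Then $P(0)$ and $Q(0)$ project isomorphically onto $F_V$ and $F_{V^*}$, so that
\[
\dim P(0)+\dim Q(0)=h. \tag{4.1}
\]
Both $P$ and $Q$ are nondegenerate, because $V$ and $V'$ are the only proper nonzero subrepresentations of $R$.

\begin{stm}{Proposition 4.3}
If $V'\not\simeq V$ is a Galois conjugate of $V$, then the $\m$-modules $H_V$ and $H_{V'}$ are not isomorphic.
\end{stm}
\begin{pf}
In case (b) there is no such $V'$. In the other cases suppose that $T$ exists, and let $P$ and $Q$ be as above. We have $\dim R=2d$ and $\dim(\gamma_j-1)R=2k_j$. By Corollary 3.2 both $l_1(P)$ and $l_1(Q)$ are at least $k$. By Lemma 2.4 both are equal to $k$.

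In case (c) we get in the same way $l_j(P)=l_j(Q)=k_j$ for all $j$. Then (4.1) and Proposition 2.3(ii) give $h\le2k\kappa$, which is false.

In case (a) with $g_Y\ge1$, Proposition 2.3(i) gives $h\le k(\rho(P)+\rho(Q))\le2kd$. This contradicts $h\ge bk$.

There remains case (a) with $g_Y=0$. By Proposition 2.3(ii) and Lemma 2.4 there are two indices $j\ge2$ for which $\nabla_{z_j}$ preserves neither $\Lambda(P,0)$ nor $\Lambda(Q,0)$. For these, $l_1(P,z_j)$ and $l_1(Q,z_j)$ are at most $k-1$; in particular $k_j>0$. Take the one with the smaller $k_j$. Proposition 2.3(i), applied with $D=z_j$, gives
\[
h\le l_j(P)+l_j(Q)+(k-1)\bigl(\rho(P)+\rho(Q)\bigr)\le2k_j+2(k-1)d .
\]
On the other hand $h\ge2k_j+(b-2)k-2d$ by (1). Hence $b\le2d+2$, a contradiction.
\end{pf}

\begin{pf}[Proof of the Theorem]
If $V$ is orthogonal or symplectic, the cup product gives an invariant alternating or symmetric form on $H_V$. So $\m_V$ is $\mathfrak{sp}(H_V)$ or $\mathfrak{so}(H_V)$ respectively. If $V\not\simeq V^*$, then $H_V$ is not self-dual by Proposition 4.3, and $\m_V=\mathfrak{sl}(H_V)$. The same holds for all conjugates $V'$ of $V$.

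The derived algebra of the centralizer of $G$ in $\mathfrak{sp}(H^1(A_W,\C))$ is therefore the product of the $\m_{V'}$, where $V'$ runs through the conjugates of $V$ up to duality. Suppose that $\m$ does not map onto this product. Then one simple ideal of $\m$ maps isomorphically onto two of the factors. An automorphism of a classical simple algebra other than $\mathfrak{so}_8$ takes the standard representation to itself or to its dual, so this contradicts Proposition 4.3. The algebra $\mathfrak{so}_8$ does not occur: for symplectic $V$ we are in case (a) or (c) with $k\ge2$, and then $h>8$. Thus $\m$ maps onto the product.

Now fix $Y$ and $z_2,\dots,z_n$ arbitrarily, and move only $z_1$. The resulting loops form a normal subgroup of the mapping class group, namely the kernel of the map which forgets $z_1$. So their monodromy algebra $\m'$ is an ideal of $\m$. It is defined over $\Q$ and does not depend on the fixed data. If $\m'$ acted trivially on $H_V$, the theorem of the fixed part would give $\theta_1=0$ on $H_V$ at every point of $\cT$. This is not the case. Hence $\m'$ acts nontrivially on every $H_{V'}$, and it also maps onto the product. This proves the assertion on monodromy.

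For very general branch points, every endomorphism of $A_W$ deforms with the covering. The monodromy group acts on the lattice $\End(A_W)$ and preserves the positive definite Rosati form, so it acts through a finite group. Hence $\End(A_W)$ commutes with $\m'$. Now
\[
H^1(A_W,\C)=\bigoplus_{V'}H_{V'}\otimes V'^*,
\]
and the $H_{V'}$ are pairwise non-isomorphic irreducible $\m'$-modules. So the commutant of $\m'$ is the image of $\C[G]$. It follows that $\End_\Q(A_W)$ is the simple factor of $\Q[G]$ belonging to $W$, which is the algebra of $n_W\times n_W$ matrices over $D_W^{\rm op}\simeq D_W$. Since $A_W\sim B_W^{\,n_W}$, we get $\End_\Q(B_W)\simeq D_W$, and $B_W$ is nonzero and simple.
\end{pf}

The proof shows that it is enough for one branch point with $k_j=k$ to be very general. The others may be arbitrary.

\begin{stm}{Proposition 4.4}
Let $W\not\simeq W'$ be two representations satisfying the hypotheses of the theorem, with constituents $V$ and $V'$. Suppose that more than $2(\dim V+\dim V')$ of the $\gamma_j$ act nontrivially on $V\oplus V'$. Then $B_W$ and $B_{W'}$ are not isogenous for very general branch points.
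\end{stm}
\begin{pf}
Suppose they are isogenous. After conjugating $V'$, we get as above an isomorphism $H_V\to H_{V'}$ of $\m'$-modules. The algebra $\m$ acts on each side through a single simple ideal, which must lie in $\m'$. So this is an isomorphism of $\m$-modules. Let $R$, $P$, $Q$ be as in (4.1), and put $r=\dim R$. Choose $j$ such that $K=\dim(\gamma_j-1)R$ is positive and minimal. The numbers $l_j(P)$ and $l_j(Q)$ are positive and their sum is at most $K$. So Proposition 2.3(i) gives $h\le(K-1)r$. But adding the formulas (1) for $V$ and $V'$ gives $2h>2rK-2r$.
\end{pf}

In particular, if $b>6d$ for every nontrivial irreducible representation, then for very general branch points $\prod_{W\ne1}B_W^{\,n_W}$ is the decomposition of the Prym variety $P(X/Y)$ into powers of pairwise non-isogenous simple factors.

The conjecture of [LLS] is stated for the whole Zariski closure of the monodromy on $H_V$, and this form follows at once. A closed subgroup of $GL(H_V)$ with identity component $SL(H_V)$ is the product of $SL(H_V)$ and a finite central group. For symplectic $V$ the monodromy commutes with a quaternionic structure on $H_V$, so it has positive determinant and lies in $SO(H_V)$.

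\sect{5. Examples}

\noindent{\bf 5.1. The symmetric groups}
\medskip

\noindent
Let $G=S_{d+1}$ and let $V$ be the standard representation. The transpositions $(1\,2),(2\,3),\dots,(d\ d+1)$, each taken twice in succession, define a $G$-covering of $\PP^1$ with $b=2d$ and all $k_j=1$. By (1) we have $h=0$, that is $B_W=0$. So condition (b) is optimal for every $d$.

\bigskip
\noindent{\bf 5.2. The groups $\mu_6\wr S_d$}
\medskip

\noindent
Let $G$ be the group of monomial $d\times d$ matrices whose nonzero entries are sixth roots of unity, and let $V=\C^d$. Put $\omega=\exp(2\pi i/6)$. Take each of the $d-1$ adjacent transpositions twice in succession, and then six times the matrix $\operatorname{diag}(\omega,1,\dots,1)$. These elements generate $G$ and have product $1$. They define a covering of $\PP^1$ with
\[
b=2d+4,\qquad e=\kappa=1,\qquad h=4 .
\]
By (1.1) we have $\dim F_{V^*}=-d+(d-1)+1=0$. So $B_W$ is an abelian fourfold on whose tangent space $D_W=\Q(\omega)$ acts by scalars. Hence
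\[
B_W\sim(\C/\Z[\omega])^4
\]
for every position of the branch points, and the monodromy is finite. For $d=1$ this is a classical case of finite hypergeometric monodromy (see [DM]).

Equality holds here in both (a) and (c). So for monomial representations of any degree $d$ the bound $2d+4$ cannot be lowered, and neither can the bound in (c) for $\kappa=1$. The least constant which works in the conjecture of [LLS] for all genera and all representations of degree $d$ lies between $2d+4$ and $6d$. For $d>1$ its exact value remains open.

\bigskip
\noindent{\bf 5.3. The examples of Lange and Recillas}
\medskip

\noindent
All characters of $S_4$, $A_5$, the dihedral groups and the quaternion group are real, so $e=1$ for each of their representations. Let for instance $G=A_5$. Then $b=n$ for every nontrivial $V$, and [LR] gives
\[
JX\sim JY\times P(X_{A_4}/Y)^4\times P(X_{D_5}/Y)^5\times P(X_{Z_5}/X_{D_5})^3 ,
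\]
where $X_M=X/M$. For any $Y$ and any $n\ge11$ very general branch points, the three Prym varieties are simple. Their endomorphism algebras are $\Q$, $\Q$ and $\Q(\sqrt5)$. This follows from (b) for the first two and from (a) for the third.

\vspace{0.8cm}
\begin{center}{\bf References}\end{center}
\begin{itemize}
\item[{[CM]}] Collingwood, D., McGovern, W.: Nilpotent orbits in semisimple Lie algebras, Van Nostrand Reinhold (1993).
\item[{[CW]}] Chevalley, C., Weil, A.: \"Uber das Verhalten der Integrale erster Gattung bei Automorphismen des Funktionenk\"orpers, Abh. Math. Sem. Univ. Hamburg 10 (1934), 358--361.
\item[{[D1]}] Deligne, P.: Th\'eorie de Hodge II, Publ. Math. IHES 40 (1971), 5--57.
\item[{[D2]}] Deligne, P.: Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques, Proc. Sympos. Pure Math. 33, part 2 (1979), 247--289.
\item[{[DM]}] Deligne, P., Mostow, G. D.: Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IHES 63 (1986), 5--89.
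\item[{[LL]}] Landesman, A., Litt, D.: Applications of the algebraic geometry of the Putman--Wieland conjecture, arXiv:2209.00718.
\item[{[LLS]}] Landesman, A., Litt, D., Sawin, W.: Big monodromy for higher Prym representations, arXiv:2401.13906.
\item[{[LR]}] Lange, H., Recillas, S.: Abelian varieties with group action, J. reine angew. Math. 575 (2004), 135--155.
\item[{[Lo]}] Looijenga, E.: Prym representations of mapping class groups, Geom. Dedicata 64 (1997), 69--83.
\item[{[MN]}] Menet, G., Nguyen, D.-M.: Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity, arXiv:2310.10401.
\item[{[Ro]}] Rojas, A. M.: Group actions on Jacobian varieties, Rev. Mat. Iberoam. 23 (2007), 397--420.
\item[{[S]}] Serre, J.-P.: Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate, Ast\'erisque 65 (1979), 155--188.
\item[{[SW]}] Segal, G., Wilson, G.: Loop groups and equations of KdV type, Publ. Math. IHES 61 (1985), 5--65.
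\item[{[V]}] Venkataramana, T. N.: Monodromy of cyclic coverings of the projective line, Invent. Math. 197 (2014), 1--45.
\end{itemize}
\end{document}
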